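\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\bcal}{\mathcal{B}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}

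\begin{document}

\title{Stable Splittings for Loop Spaces of\\ Real Stiefel Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We use orthogonal calculus to decide when the loop space of a real Stiefel manifold has a stable splitting of Mitchell--Richter type. For $k\geqslant 2$, the suspension spectrum of $\Omega V_{n,k}$ is the wedge of its homogeneous layers if and only if $n\geqslant 2k$. The summands are then Thom spaces of explicit vector bundles. More generally, we split the space of maps from a polyhedron in $\rr^d$ to $V_{n,k}$ when $n\geqslant (d+1)k$. This is a common extension of theorems of Miller, Snaith and B\"odigheimer. As an application, we split free loop spaces of Stiefel manifolds and spaces of immersions.
\end{abstract}

\section{Introduction}

A stable splitting reduces the study of a large space, in every homology theory at once, to the study of a list of small ones. There are two classical sources of such splittings. Snaith \cite{Sna74} split the iterated loop spaces of spheres, and B\"odigheimer \cite{Bod87} extended this to spaces of maps from a polyhedron. Miller \cite{Mil85} split the real, complex and quaternionic Stiefel manifolds into Thom spaces over Grassmannians. Since a sphere is a Stiefel manifold, one can ask for a theorem which contains both.

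Over the complex numbers this is understood for a single loop. Mitchell and Richter filtered the loop space of a complex Stiefel manifold. The filtration splits for $\Omega SU(n)$, see \cite{Cra87}, and Arone \cite{Aro01} proved that it splits in general by recognising its quotients as the homogeneous layers of a tower in Weiss's calculus \cite{Wei95}. Later work treats $\Omega(U(n)/O(n))$ and $\Omega(U(2n)/Sp(n))$ \cite{CM88}, the action of complex conjugation \cite{Tyn16} and multiplicative structures \cite{HY19}. None of it applies to the manifold $V_{n,k}$ of orthonormal $k$--frames in $\rr^n$. Whether $\Omega V_{n,k}$, and in particular $\Omega SO(n)$, has a similar splitting is recorded as a long-standing question in \cite{Tyn16}.

The real tower has layers just as the complex one does, so we take the question to be whether $\Sigma^\infty\Omega V_{n,k}$ is the wedge of its layers. We first identify them. Let $M_r$ be the manifold of pairs $(\alpha,\varphi)$, up to the action of $O(r)$, where $\alpha$ is a symmetric $r\times r$ matrix and $\varphi\colon\rr^r\to\rr^k$ is a linear map which kills no eigenvector of $\alpha$. It carries a tautological bundle $E$ of rank $r$, and the $r^{th}$ layer is the Thom spectrum of
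\[
\xi_r=\Lambda^2E\oplus\Hom(E,\rr^{n-k})-\Sym^2E .
\]
Theorem \ref{thm:loops} then gives the answer. For $k\geqslant2$,
\[
\Sigma^\infty\Omega V_{n,k}\simeq\bigvee_{r\geqslant1}M_r^{\xi_r}
\qquad\text{if and only if}\qquad n\geqslant 2k .
\]
In this range $\xi_r$ is a vector bundle, so the summands are Thom spaces. Outside it, the first layer is not a stable retract of any space. This rules out a splitting of this type for $\Omega SO(n)$, for every $n\geqslant 3$.

The positive half is a case of theorem \ref{thm:main}. If $K_0\subset K$ are compact polyhedra in $\rr^d$, with $n\geqslant(d+1)k$ and $n-k>\dim K$, then
\[
\Sigma^\infty_+\Map_*(K/K_0,V_{n,k})\simeq\bigvee_{r\geqslant0}D_r(K/K_0)
\]
for explicit finite spectra $D_r$. For $d=0$ this is Miller's splitting and for $k=1$ it is the theorem of Snaith and B\"odigheimer for spheres. To our knowledge the splitting of $\Omega^dV_{n,k}$ is new for each $d\geqslant1$ and $k\geqslant2$. It is $O(k)$--equivariant, and no smaller value of $n$ admits an equivariant splitting of this kind.

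Our starting point is the treatment of orthogonal calculus by Barnes and Oman \cite{BO13}. They regard a $k^{th}$ derivative as a module over the non-standard sphere spectrum $U\mapsto S^{kU}$, and use these modules to classify homogeneous functors. We apply this idea in two variables. In the first, a Stiefel manifold is itself a derivative, namely the $k^{th}$ derivative of $U\mapsto S^{nU}$. It follows that the suspension spectrum of a mapping space into $V_{n,k}$ is a spectrum of module maps, and truncating the modules gives a tower with computable layers. In the second variable, which enlarges $\rr^n$, the classification shows that these layers are homogeneous.

To split the tower we need a filtration running in the opposite direction. This is where the bound on $n$ enters. An isometry $\rr^k\to\rr^k\otimes\rr^{d+1}$ has eigenvalues in the sphere $S^d$, and its eigenspaces are mutually orthogonal. Counting the eigenvalues in a box gives a thickening of Miller's filtration. Unlike Miller's filtration, the thickening is respected by the diagonal map, provided that the box is subdivided at the same time.

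Several of our tools are borrowed. Splitting a tower by an opposite filtration is the method of \cite{Aro01}, where it is traced back to Goodwillie. The calculation of derivatives in section \ref{sec:diff} is a case of \cite[Example 5.7]{Wei95}. Our tower is modelled on that of \cite{Aro99} and is close in spirit to \cite{MT24}. Cutting a space along parallel slabs is a standard device of manifold calculus, and the flow in section \ref{sec:weight} is a version of Frankel's \cite{Fra65}. The new step is the eigenvalue filtration and its use on mapping spaces.

Two questions remain. For $d\geqslant2$ we do not determine the best bound for a non-equivariant splitting. For $n<2k$ we do not classify decompositions whose summands are not the layers. These can exist for exceptional reasons, such as the isomorphism $\mathrm{Spin}(6)\cong SU(4)$.

\subsubsection*{Organisation}
Section \ref{sec:back} recalls what we need from orthogonal calculus and section \ref{sec:diff} writes a Stiefel manifold as a derivative. We build the tower in section \ref{sec:tower} and the opposite filtration in section \ref{sec:weight}. These are combined in section \ref{sec:split}. We specialise to loop spaces in section \ref{sec:loops}, where we also prove that our bounds are sharp. Section \ref{sec:app} contains the applications.

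\section{Homogeneous functors and jet categories}\label{sec:back}

We fix our notation and collect some results from \cite{Wei95} and \cite{BO13}. We work in $\infty$--categories of spectra and diagrams of spectra, so limits, tensor products and mapping spectra are derived. An equivariant equivalence is an equivariant map which is an underlying equivalence. The one-point compactification of a space $Y$ is written $Y^c$.

All vector spaces are real, finite dimensional and equipped with an inner product, so we may identify $U\otimes W$ with $\Hom(U,W)$. The space of linear isometries from $W$ to $H$ is $\St(W,H)$. Throughout, $\dim W=k$ and $\dim H=n$, so that $\St(W,H)=V_{n,k}$. This space is $(n-k-1)$--connected. Once a basepoint $\iota$ is chosen, $V$ denotes the orthogonal complement of $\iota(W)$.

\begin{definition}
The \textbf{jet category} $\jcal_W$ has the inner product spaces as its objects. The space $\jcal_W(U,U')$ is the Thom space of the bundle over $\St(U,U')$ whose fibre at $f$ is $(U'-f(U))\otimes W$.
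\end{definition}

In particular $\jcal_W(0,U)=S^{U\otimes W}$, and $\jcal_0$ is the category of linear isometries. Restriction of spectrum-valued functors along $\jcal_W\to\jcal_{W\oplus\rr}$ has a right adjoint $\ind$, called \textbf{differentiation}. By \cite[Section 4]{BO13} there is a natural fibre sequence
\begin{equation}\label{eq:ind}
(\ind F)(U)\longrightarrow F(U)\longrightarrow\Omega^WF(U\oplus\rr).
\end{equation}

Functors on $\jcal_W$ can also be described as modules. Give the category of functors from inner product spaces and isometric isomorphisms to spectra the Day convolution product, with unit $\mathbf 1$. The rule
\[
A_W(U)=\Sigma^\infty S^{U\otimes W}
\]
defines a commutative algebra with an augmentation $A_W\to\mathbf 1$. Its modules are the functors on $\jcal_W$, see \cite[Section 7]{BO13} and \cite{MMSS01}. For $W=0$ the tensor product over $A_0$ is Day convolution on $\jcal_0$. An isometry $W\to H$ induces a map of $A_0$--algebras $A_W\to A_H$.

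Now consider functors from $\jcal_0$ to spectra, with variable $Z$. The $r$--polynomial approximation $T_r$ is exact, and an $r$--polynomial functor is $(r+1)$--polynomial. A functor is \textbf{$r$--homogeneous} if it is $r$--polynomial and is killed by $T_{r-1}$, in which case it is killed by $T_j$ for all $j<r$. Such functors are closed under finite limits. By the classification of \cite[Sections 10 and 11]{BO13}, they are the functors
\begin{equation}\label{eq:homog}
Z\longmapsto(\Theta\wedge S^{\rr^r\otimes Z})_{hO(r)}
\end{equation}
for $\Theta$ a spectrum with an $O(r)$--action. The following lemma is the splitting principle of \cite{Aro01}.

\begin{lemma}\label{lem:opposite}
Suppose that a functor $P$ has a finite filtration and a finite tower
\[
0=P_{-1}\to P_0\to\dots\to P_s=P=Q_s\to\dots\to Q_0\to Q_{-1}=0 .
\]
Assume that the cofibre of $P_{r-1}\to P_r$ and the fibre of $Q_r\to Q_{r-1}$ are $r$--homogeneous for all $r$. Then each map $Q_r\to Q_{r-1}$ has a section.
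\end{lemma}

\begin{proof}
Both of the maps $P_{r-1}\to P\to Q_{r-1}$ are $T_{r-1}$--equivalences. The two ends are $(r-1)$--polynomial, so the composite is an equivalence. It factors through $Q_r$.
\end{proof}

\section{Stiefel manifolds as derivatives}\label{sec:diff}

We differentiate the functor $U\mapsto S^{U\otimes H}$ a total of $k$ times. The result is known, but we need it for a specific map, so we include the proof.

\begin{proposition}\label{prop:derivative}
For every spectrum $Y$, the rule $g\mapsto1\otimes g$ induces an equivalence
\[
Y\wedge\St(W,H)_+\longrightarrow\Nat_{\jcal_0}(S^{-\otimes W},Y\wedge S^{-\otimes H}).
\]
\end{proposition}

\begin{proof}
Define a functor on $\jcal_W$ by
\[
F_W(U)=Y\wedge\St(W,H)_+\wedge S^{U\otimes H},
\]
where a morphism $(f,x)$ sends $(g,h)$ to $(g,(f\otimes1)h+(1\otimes g)x)$. Restricting isometries from $W\oplus\rr$ to $W$ gives a map of functors on $\jcal_W$, with adjoint $F_{W\oplus\rr}\to\ind F_W$. We claim that this adjoint is an equivalence.

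For $F=F_W$, the second map of (\ref{eq:ind}) is the smash product of $Y\wedge S^{U\otimes H}$ with
\[
\Sigma^\infty_+\St(W,H)\longrightarrow\Omega^W\Sigma^\infty(\St(W,H)_+\wedge S^H).
\]
Let $\gamma$ be the bundle whose fibre at $g$ is $H-g(W)$. Since $\gamma\oplus W$ is the trivial bundle $H$, the target is the Thom spectrum of $\gamma$ and the map is the zero section. Its fibre is the suspension spectrum of the unit sphere bundle of $\gamma$, which is $\St(W\oplus\rr,H)$. The null-homotopy supplied by the extra coordinate of $\jcal_{W\oplus\rr}$ runs along the ray through $g(0,1)$. This is the null-homotopy which identifies the sphere bundle with the fibre, so the claim holds.

Composing these equivalences along a flag in $W$ gives an equivalence from $F_W(U)$ to $\Nat_{\jcal_0}(\jcal_W(U,-),F_0)$. Now take $U=0$.
\end{proof}

\begin{corollary}\label{cor:powers}
For a finite set $C$ there is an equivalence
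\[
\Sigma^\infty_+\St(W,H)^C\longrightarrow\map_{A_0}\Big(\bigotimes_{C}A_W,A_H\Big),
\]
where the tensor product is taken over $A_0$. It sends a family of isometries to the product of the corresponding algebra maps.
\end{corollary}

\begin{proof}
By the definition of Day convolution, the target is the spectrum of transformations
\[
\bigwedge_{c\in C}S^{U_c\otimes W}\longrightarrow\Sigma^\infty\bigwedge_{c\in C}S^{U_c\otimes H}
\]
which are natural in each $U_c$. Apply proposition \ref{prop:derivative} to one variable at a time.
\end{proof}

\section{The tower of a mapping space}\label{sec:tower}

We now replace the finite set $C$ by a finite based complex $L$. Fix a basepoint $\iota\in\St(W,H)$, which makes $A_H$ an $A_W$--algebra. Nothing in this section requires $n$ to be large compared to $k$.

\begin{definition}
Let $A_W[L]$ be the tensor of $A_W$ with the underlying space of $L$, formed in commutative $A_0$--algebras. It is an $A_W$--algebra through the basepoint of $L$. Let $A_H^{\leqslant r}$ be the quotient module of $A_H$ which agrees with $A_H$ in dimensions at most $r$ and vanishes in higher dimensions. Define
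\[
N(L)=\map_{A_W}(A_W[L],A_H),\qquad N_r(L)=\map_{A_W}(A_W[L],A_H^{\leqslant r}).
\]
\end{definition}

Thus $N(L)$ is the limit of the $N_r(L)$. Geometric realisations of commutative algebras are computed on underlying modules, so $N$ and $N_r$ take realisations to totalisations. There are natural maps
\[
\Map_*(L,\St(W,H))\longrightarrow\Alg_{A_W}(A_W[L],A_H)\longrightarrow\Omega^\infty N(L),
\]
and we write $\theta$ for the adjoint of the composite.

\begin{proposition}\label{prop:converge}
The map $\theta\colon\Sigma^\infty_+\Map_*(L,\St(W,H))\to N(L)$ is an equivalence if $L$ is a finite set or if $\dim L<n-k$.
\end{proposition}

\begin{proof}
If $L=C_+$ then $A_W[L]$ is the $A_W$--module induced from $\bigotimes_CA_W$, so corollary \ref{cor:powers} applies. In general, write $L$ as the realisation of a finite simplicial set $L_\bullet$ of dimension $c>0$ and put $X=\St(W,H)$. By the first case, $\theta$ is the canonical map
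\[
\Sigma^\infty_+\Map_*(L,X)\longrightarrow\Tot\Sigma^\infty_+\Map_*(L_\bullet,X).
\]
The space $X$ is $c$--connected. The normalised term in degree $q$ is a wedge of spectra $\Sigma^\infty X^{\wedge j}$ with $jc\geqslant q$, so the $q^{th}$ fibre of the $\Tot$ tower has no homotopy below degree $q/c$. Hence the totalisation is connective and its homology is computed by the homology spectral sequence of $\Map_*(L_\bullet,X)$. For a $c$--connected target and a source of dimension $c$, this spectral sequence converges strongly to the homology of the mapping space \cite[Section 4]{Bou87}. Thus $\theta$ is a homology isomorphism of connective spectra.
\end{proof}

The layers of the tower are described by configuration spaces of the kind introduced in \cite{Seg77}. Consider orthogonal decompositions $\rr^r=\bigoplus_{t\in L}E_t$ indexed by the points of $L$. We topologise the set of these as a quotient of $O(r)\times L^r$, so that summands are added when their labels meet.

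\begin{definition}
Let $\mcal_r(L)$ be the space of pairs consisting of such a decomposition and a linear map $\varphi\colon\rr^r\to W$, where $E_t=0$ at the basepoint and $\varphi$ is injective on each $E_t$. The \textbf{$r^{th}$ layer} is
\[
D_r(L)=\map\big(\mcal_r(L)^c,\Sigma^\infty S^{\rr^r\otimes H}\big)^{hO(r)} .
\]
\end{definition}

The group $O(r)$ acts freely on $\mcal_r(L)$. The compactification is functorial for based maps of $L$, with a pair sent to infinity when it ceases to satisfy the two conditions. If $\Inj$ denotes the space of injective linear maps, then for a finite set $C$ we have
\begin{equation}\label{eq:wedge}
\mcal_r(C_+)^c=\bigvee_{\sum r_c=r}O(r)_+\wedge_{\prod O(r_c)}\bigwedge_{c\in C}\Inj(\rr^{r_c},W)^c .
\end{equation}

\begin{proposition}\label{prop:layers}
The fibre of $N_r(L)\to N_{r-1}(L)$ is $D_r(L)$. It is a finite spectrum with no homotopy below degree $r(n-k-\dim L)$. If $H=H_0\oplus Z$ and $\iota$ takes values in $H_0$, then $D_r(L)$ is an $r$--homogeneous functor of $Z$.
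\end{proposition}

\begin{proof}
The fibre of $A_H^{\leqslant r}\to A_H^{\leqslant r-1}$ is concentrated in dimension $r$, so $A_W$ acts on it through the augmentation. The fibre we want is therefore
\[
\map\big((\mathbf 1\otimes_{A_W}A_W[L])(\rr^r),\Sigma^\infty S^{\rr^r\otimes H}\big)^{hO(r)} .
\]
Put $I=\mathbf 1\otimes_{A_0}A_W$. Base change gives $\mathbf 1\otimes_{A_W}A_W[L]\simeq\mathbf 1\otimes_I I[L]$, where $I[L]$ is the tensor of $I$ with $L$.

The collapse maps $S^{\Hom(U,W)}\to\Inj(U,W)^c$ are multiplicative, and for $U\neq0$ they send $0$ to the basepoint. So they induce a map of commutative algebras $I\to\Sigma^\infty\Inj(-,W)^c$. Filter $A_W$ by the rank of a linear map $U\to W$. The $j^{th}$ quotient is the free $A_0$--module on the $O(j)$--space $\Inj(\rr^j,W)^c$, placed in dimension $j$. It follows that our map is an equivalence. By (\ref{eq:wedge}) we obtain
\[
(\mathbf 1\otimes_II[L])(\rr^r)\simeq\Sigma^\infty\mcal_r(L)^c,
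\]
naturally in the finite based set $L$.

Now let $L=|L_\bullet|$. The degeneracies of $\mcal_r(L_\bullet)^c$ are inclusions of wedge summands. Each summand involves at most $r$ simplices of $L_\bullet$, so it is degenerate in degrees above $r\dim L$. The evident map $|\mcal_r(L_\bullet)^c|\to\mcal_r(L)^c$ is a continuous bijection from a compact space to a Hausdorff space. This extends the equivalence to $L$ and identifies the fibre.

By polar decomposition, $\Inj(\rr^j,W)^c$ is the Thom space of a vector bundle over the closed free $O(j)$--manifold $\St(\rr^j,W)$. Hence each space (\ref{eq:wedge}) is built from finitely many free cells $O(r)_+\wedge S^i$ with $i\leqslant rk$. So $\mcal_r(L)^c$ is built from finitely many with $i\leqslant r(k+\dim L)$. Each of these contributes a cell of dimension $rn-i$ to $D_r(L)$.

Finally, for maps out of a finite free complex, the norm map identifies homotopy fixed points with homotopy orbits twisted by the adjoint representation \cite{Kle01}. Hence $D_r(L)$ has the form (\ref{eq:homog}).
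\end{proof}

\begin{rmk}
When $\dim L<n-k$, the map from $\Sigma^\infty_+\Map_*(L,\St(W,H))$ to $N_r(L)$ has a fibre whose connectivity grows like $(r+1)\dim Z$. By \cite{Wei98} it is a $T_r$--equivalence. So the $N_r(L)$ form the Weiss tower, which justifies our terminology. We will not use this fact.
\end{rmk}

\section{Eigenvalues and the weight filtration}\label{sec:weight}

From now until the end of section \ref{sec:split} we take
\[
H=(W\otimes\rr^{d+1})\oplus Z,\qquad X=\St(W,H).
\]
We identify the unit sphere $S^d\subset\rr^{d+1}$ with $\rr^d\cup\{\infty\}$ by stereographic projection. The basepoint of $X$ is $\iota(u)=u\otimes\infty$.

\begin{definition}
The \textbf{eigenspace} of $g\in X$ at $e\in S^d$ is
\[
\Eig_e(g)=\{u\in W\mid g(u)=u\otimes e\}.
\]
The \textbf{weight} of $g$ in a subset $B\subset S^d$ is $\wt_B(g)=\sum_{e\in B}\dim\Eig_e(g)$.
\end{definition}

\begin{lemma}\label{lem:orth}
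Eigenspaces at distinct points are orthogonal. If $B\subset\rr^d$ is compact, then $\wt_B(g)\leqslant\rank(g-\iota)$ and the function $\wt_B$ is upper semicontinuous.
\end{lemma}

\begin{proof}
If $u\in\Eig_e(g)$ and $u'\in\Eig_{e'}(g)$, then
\[
\langle u,u'\rangle=\langle gu,gu'\rangle=\langle u,u'\rangle\langle e,e'\rangle .
\]
For $e\neq e'$ this forces $\langle u,u'\rangle=0$. The inequality follows, since $\Eig_\infty(g)$ is the kernel of $g-\iota$. Moreover $\wt_B(g)\geqslant r$ if and only if $g$ has $r$ orthonormal eigenvectors with eigenvalues in $B$. By compactness this is a closed condition.
\end{proof}

Next we show that dilations of $\rr^d$ act on $X$, and that they push the eigenvalues out to infinity.

\begin{lemma}\label{lem:flow}
For each $t\in\rr^d$ there is a continuous action $\delta$ of the positive reals on $X$ with the following properties.
\begin{enumerate}
\item The eigenspace of $\delta_\lambda g$ at $t+\lambda(e-t)$ is $\Eig_e(g)$, and its eigenspace at $\infty$ is $\Eig_\infty(g)$.
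\item If $g_i\to g$, $\lambda_i\to\infty$ and $\delta_{\lambda_i}g_i\to h$, then $\rank(h-\iota)\leqslant\dim\Eig_t(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $W\oplus H$ the quadratic form $-|x|^2+|y|^2$. Sending $g$ to its graph $\Gamma_g$ identifies $X$ with the space of totally isotropic subspaces of dimension $k$. We have
\[
W\oplus H=(W\otimes\rr^{1,d+1})\oplus Z,
\]
so the Lorentz group of $\rr^{1,d+1}$ acts on $X$. A point $e\in S^d$ gives a null vector $\nu_e=(1,e)$, and $u\in\Eig_e(g)$ if and only if $u\otimes\nu_e\in\Gamma_g$.

Let $\delta_\lambda$ be the Lorentz transformation which multiplies $\nu_\infty$ by $\lambda$, multiplies $\nu_t$ by $\lambda^{-1}$ and fixes their orthogonal complement. On null lines it induces the dilation of $\rr^d$ with centre $t$ and ratio $\lambda$. This proves the first statement.

For the second, write $W\oplus H=(W\otimes\nu_\infty)\oplus H'\oplus(W\otimes\nu_t)$, where $H'$ is the positive definite complement of the other two summands. An isotropic vector with no component in $W\otimes\nu_\infty$ must lie in $W\otimes\nu_t$. So the projection $\pi\colon\Gamma_g\to W\otimes\nu_\infty$ has rank $k-\dim\Eig_t(g)$. Any $x\in\Gamma_g$ is a limit of vectors $x_i\in\Gamma_{g_i}$, and then $\lambda_i^{-1}\delta_{\lambda_i}x_i$ converges to $\pi(x)$. Hence $\Gamma_h$ contains the image of $\pi$, and $\dim\Eig_\infty(h)\geqslant k-\dim\Eig_t(g)$.
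\end{proof}

\begin{definition}
Let $\bcal$ be a finite family of non-empty compact convex subsets of $\rr^d$ and let $\bcal_0$ be a subfamily. The \textbf{weight filtration} and the \textbf{rank filtration} are the following subspaces of $X^{\bcal}$.
\begin{align*}
\Phi_r&=\Big\{(g_B)\ \Big|\ \wt_B(g_B)=0\text{ for }B\in\bcal_0,\ \ \sum_B\wt_B(g_B)\leqslant r\Big\}\\
R_r&=\Big\{(g_B)\ \Big|\ g_B=\iota\text{ for }B\in\bcal_0,\ \ \sum_B\rank(g_B-\iota)\leqslant r\Big\}
\end{align*}
\end{definition}

By lemma \ref{lem:orth}, $\Phi_r$ is an open set containing $R_r$. Both are functors of $Z$, and both filtrations are constant for $r\geqslant k|\bcal|$.

\begin{proposition}\label{prop:weight}
The inclusion $R_r\to\Phi_r$ is a weak equivalence. The cofibre of $\Sigma^\infty_+\Phi_{r-1}\to\Sigma^\infty_+\Phi_r$ is an $r$--homogeneous functor of $Z$.
\end{proposition}

\begin{proof}
Choose a point $t_B$ in each $B$, and let $\delta_\lambda$ act on the $B^{th}$ coordinate as in lemma \ref{lem:flow}, with centre $t_B$. This action preserves $R_r$. For $\lambda\geqslant1$ the weight of $\delta_\lambda g$ in $B$ is the weight of $g$ in a shrunken copy of $B$, which lies inside $B$ by convexity. So $\delta_\lambda$ also preserves $\Phi_r$ for $\lambda\geqslant1$.

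The set $R_r$ is compact and semi-algebraic, so it is a strong deformation retract of some neighbourhood $\mathcal N\subset\Phi_r$. We claim that $\delta_\lambda$ moves any compact subset of $\Phi_r$ into $\mathcal N$ once $\lambda$ is large. Otherwise there would be a sequence $g_i\to g$ in that subset, and $\lambda_i\to\infty$, such that $\delta_{\lambda_i}g_i$ converges to some $h\notin R_r$. But lemma \ref{lem:flow} gives
\[
\rank(h_B-\iota)\leqslant\dim\Eig_{t_B}(g_B)\leqslant\wt_B(g_B)
\]
for every $B$, so $h\in R_r$. This proves the claim. Hence every map $(D^j,S^{j-1})\to(\Phi_r,R_r)$ can be deformed, as a map of pairs, into $R_r$. The first statement follows.

The inclusions $R_{r-1}\to R_r$ are cofibrations, so it remains to examine $R_r/R_{r-1}=(R_r-R_{r-1})^c$. We use the description of the strata in \cite{Mil85} and \cite{Cra87}. The Cayley transform identifies the set of $g$ with $\rank(g-\iota)=j$ with the total space of $\Lambda^2E\oplus\Hom(E,V)$ over the Grassmannian of $j$--planes $E\subset W$, naturally in $V$. Here $V$ is the sum of $Z$ and a fixed space.

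Taking products, $R_r/R_{r-1}$ is the Thom space of a bundle $\eta\oplus\Hom(E,Z)$ over a closed manifold, where $E$ has rank $r$ and neither $\eta$ nor $E$ depends on $Z$. This has the form (\ref{eq:homog}), with $\Theta$ the Thom spectrum of $\eta$ over the frame bundle of $E$.
\end{proof}

\section{The splitting of the tower}\label{sec:split}

We approximate a mapping space by a finite diagram of powers of $X$, whose maps are diagonals and projections. Each factor of $X$ is attached to a box in $\rr^d$, and the weight filtration then passes to the whole diagram. If $K_0$ is empty, $K/K_0$ means $K_+$.

\begin{proposition}\label{prop:section}
Let $K_0\subset K$ be compact polyhedra in $\rr^d$ and put $L=K/K_0$. Then each map $N_r(L)\to N_{r-1}(L)$ has a section, which is $O(W)$--equivariant and natural in $Z$.
\end{proposition}

\begin{proof}
We first reduce to the cubical case. Choose a fine cubical grid, and let $K'$ and $K_0'$ be the unions of the cubes meeting $K$ and $K_0$. If the grid is fine enough then $K/K_0$ is a homotopy retract of $K'/K_0'$. To see this, retract a neighbourhood of $K$ onto $K$ and then compress a neighbourhood of $K_0$ in $K$ into $K_0$. A retract of a map with a section has a section. So we may assume that $K$ and $K_0$ are unions of faces of the unit grid in $[0,\ell]^d$.

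Regard $[0,\ell]$ as a simplicial set with $\ell$ non-degenerate edges. Then $K$ and $K_0$ are the realisations of $d$--fold simplicial subsets of its $d$--fold external product. Let $L_{\bullet\cdots\bullet}$ be the quotient. Fix $m\geqslant r$, write $\Tot_m$ for the limit over $(\Delta_{\leqslant m})^d$, and define
\[
P=\Tot_m\Sigma^\infty_+\Map_*(L_{\bullet\cdots\bullet},X),\qquad Q_j=\Tot_mN_j(L_{\bullet\cdots\bullet}).
\]
By \cite[Lemma 1.2.4.17]{Lur17}, $\Tot_m$ can be computed as the limit over the finite poset of tuples $S=(S_1,\dots,S_d)$ of non-empty subsets of $\{0,\dots,m\}$. The tuple $S$ has multidegree $(|S_1|-1,\dots,|S_d|-1)$, and we write $L_S$ for the corresponding based set.

The spaces (\ref{eq:wedge}) are trivial for $r>k|C|$. So by propositions \ref{prop:converge} and \ref{prop:layers}, the $Q_j$ form a finite tower with limit $P$ and with $j$--homogeneous fibres. We claim that $N_j(L)\to Q_j$ is an equivalence for $j\leqslant m$. It suffices to check this on layers. A wedge summand of $\mcal_j(L_{\bullet\cdots\bullet})^c$ involves at most $j$ multisimplices, each of which has dimension at most one in each direction. Such a summand is degenerate in any direction in which its degree exceeds $j$. Hence $\Sigma^\infty\mcal_j(L_{\bullet\cdots\bullet})^c$ is $j$--skeletal in each direction, which proves the claim.

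By lemma \ref{lem:opposite}, it remains to give $P$ a finite filtration with homogeneous quotients. Choose open intervals $J_0<\dots<J_m$ whose closures are disjoint and lie in $(0,1)$. For a non-empty subset $S_a$ of $\{0,\dots,m\}$, let $O(S_a)$ be the result of deleting from $[0,\ell]$ all integer translates of the $J_i$ with $i\in S_a$. This is a disjoint union of closed intervals.

An interval of $O(S_a)$ either contains a vertex or lies within an edge, where it cuts $S_a$ into a non-empty initial segment and a non-empty final segment. These data are exactly the simplices of $[0,\ell]$ of degree $|S_a|-1$. Inclusion of intervals gives the face maps. Consequently the components of $O(S_1)\times\dots\times O(S_d)$ are boxes indexed by the multisimplices of $[0,\ell]^d$. A box meets $K$ exactly when its multisimplex lies in $K$, and likewise for $K_0$.

Let $\bcal(S)$ be the family of boxes meeting $K$ and let $\bcal_0(S)$ consist of those meeting $K_0$. Write $\Phi_j(S)$ for the associated weight filtration. If $S\subset S'$, then each $B'\in\bcal(S')$ lies in a unique $B\in\bcal(S)$. Setting $g_{B'}=g_B$ defines a map $X^{\bcal(S)}\to X^{\bcal(S')}$. The boxes $B'$ inside a given $B$ are disjoint, so
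\[
\sum_{B'\subset B}\wt_{B'}(g_B)\leqslant\wt_B(g_B).
\]
Also, if $B'$ meets $K_0$ then so does $B$. Hence this map sends $\Phi_j(S)$ to $\Phi_j(S')$, and $\Phi_j$ is a diagram on our poset. Define
\[
P_j=\lim_S\Sigma^\infty_+\Phi_j(S).
\]

For large $j$ the subspace $R_j(S)$ of $\Phi_j(S)$ is $\Map_*(L_S,X)$, and these subspaces form the diagram which defines $P$. So proposition \ref{prop:weight} shows that $P_j\simeq P$ for large $j$. It also shows that the cofibre of $P_{j-1}\to P_j$ is a finite limit of $j$--homogeneous functors, and hence is $j$--homogeneous. This is the required filtration. The tower, the filtration and the maps between them are $O(W)$--equivariant and natural in $Z$, so the same is true of the section.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K_0\subset K$ be compact polyhedra in $\rr^d$. If $n\geqslant(d+1)k$ and $n-k>\dim K$, then there is an equivalence
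\[
\Sigma^\infty_+\Map_*(K/K_0,V_{n,k})\simeq\bigvee_{r\geqslant0}D_r(K/K_0).
\]
Writing $\rr^n=(W\otimes\rr^{d+1})\oplus Z$, it is $O(W)$--equivariant and natural in $Z$.
\end{theorem}

\begin{proof}
Put $L=K/K_0$. Propositions \ref{prop:layers} and \ref{prop:section} give equivalences $N_r(L)\simeq N_{r-1}(L)\times D_r(L)$ over $N_{r-1}(L)$. Hence $N(L)$ is the product of the $D_r(L)$. Their connectivity tends to infinity, so the product agrees with the wedge. Now apply proposition \ref{prop:converge}.
\end{proof}

The summand $D_0$ is the sphere spectrum, and the projection onto it is induced by the map to a point. Removing it gives a splitting of the reduced suspension spectrum. When $k\geqslant2$ and $d\geqslant1$, the second inequality in the theorem follows from the first.

\section{Loop spaces}\label{sec:loops}

We identify the layers for a single loop as Thom spaces and show that our bounds cannot be lowered. In this section $H=W\oplus V$ for an arbitrary $V$. We write $E$ for the rank $r$ bundle associated to the free $O(r)$--space $\mcal_r(L)$.

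\begin{lemma}\label{lem:thom}
If $\mcal_r(L)$ is a smooth $O(r)$--manifold with quotient $M$, then $D_r(L)$ is the Thom spectrum of $\Hom(E,H)-TM$. In particular, $D_1(S^d)$ is the Thom spectrum of $\Hom(E,V)-\rr^d$ over the projective space $P(W)$.
\end{lemma}

\begin{proof}
Since $\mcal_r(L)^c$ is a finite free complex, $D_r(L)$ is the spectrum of compactly supported sections of the bundle of spectra $\Sigma^\infty S^{\Hom(E,H)}$ over $M$. The first statement is then Atiyah duality. For the second, $\mcal_1(S^d)=\rr^d\times(W-0)$. The quotient retracts onto $P(W)$ and has tangent bundle $\rr^d\oplus\Hom(E,W)$.
\end{proof}

\begin{proposition}\label{prop:sharp}
Let $d\geqslant1$. If $D_1(S^d)$ is a retract of the suspension spectrum of a space, then $n\geqslant2k$. If $V$ is a representation of $O(W)$ and $D_1(S^d)$ is an $O(W)$--equivariant retract of such a spectrum, then $n\geqslant(d+1)k$.
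\end{proposition}

\begin{proof}
Put $v=n-k$. The mod $2$ Thom class $u$ of $D_1(S^d)$ has degree $v-d$, and $Sq^ju=w_ju$, where $w_j$ is the Stiefel--Whitney class of $\Hom(E,V)$. The cohomology of a space is unstable, so the hypothesis forces $w_j=0$ for $j>v-d$. But $w_v$ is the $v^{th}$ power of the generator of $H^1(P(W))$. It is non-zero if $v<k$, which proves the first statement.

For the second, let $G\subset O(W)$ be the group of diagonal matrices, with coordinate characters $\chi_1,\dots,\chi_k$. Applying the same argument to homotopy orbits, the $G$--equivariant classes $w_j$ vanish for $j>v-d$. Restrict to the $i^{th}$ coordinate line, which is a fixed point of $P(W)$. The bundle becomes the representation $\chi_i\otimes V$. As $H^*(BG)$ is a polynomial ring, its top non-zero class has degree $v-m_i$, where $m_i$ is the multiplicity of $\chi_i$ in $V$. Hence $m_i\geqslant d$ for every $i$, and $v\geqslant dk$.
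\end{proof}

Now take $L=S^1=\rr\cup\{\infty\}$. By the spectral theorem, a decomposition of $\rr^r$ labelled by real numbers is a symmetric matrix $\alpha$. So $\mcal_r(S^1)$ is the open subset of $\Sym^2\rr^r\oplus\Hom(\rr^r,W)$ where $\varphi$ kills no eigenvector of $\alpha$. Its quotient is the manifold $M_r$ of the introduction.

\begin{theorem}\label{thm:loops}
Let $k\geqslant2$. For all $n\geqslant k$, the layer $D_r(S^1)$ is the Thom spectrum over $M_r$ of
\[
\xi_r=\Lambda^2E\oplus\Hom(E,\rr^{n-k})-\Sym^2E .
\]
There is an equivalence
\[
\Sigma^\infty\Omega V_{n,k}\simeq\bigvee_{r\geqslant1}M_r^{\xi_r}
\]
if and only if $n\geqslant2k$. In that case $\xi_r$ is represented by a vector bundle of rank $r(n-k-1)$.
\end{theorem}

\begin{proof}
The Lie algebra of $O(r)$ is $\Lambda^2\rr^r$, so
\[
TM_r\oplus\Lambda^2E\cong\Sym^2E\oplus\Hom(E,W).
\]
Lemma \ref{lem:thom} now identifies the layers. If $n\geqslant2k$, the equivalence is theorem \ref{thm:main} for the pair $([0,1],\{0,1\})$. If $n<2k$, it is excluded by proposition \ref{prop:sharp}.

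When $n\geqslant2k$ we may choose an embedding $W\subset V$. Consider the bundle map which over $(\alpha,\varphi)$ is given by
\[
\Sym^2E\longrightarrow\Lambda^2E\oplus\Hom(E,V),\qquad\beta\longmapsto(\alpha\beta-\beta\alpha,\ \varphi\beta).
\]
If $\beta$ lies in the kernel, then its image is an $\alpha$--invariant subspace killed by $\varphi$. A non-zero such subspace would contain an eigenvector, so $\beta=0$. The cokernel is therefore a vector bundle, and it represents $\xi_r$.
\end{proof}

The first summand is the desuspension of the stunted projective space $\rr P^{n-1}_{n-k}$. When $k=1$ the manifolds $M_r$ are contractible, and the wedge is James's $\bigvee_rS^{r(n-2)}$.

\section{Free loops and immersions}\label{sec:app}

We finish with two applications. Theorem \ref{thm:main} splits the free loop space of $V_{n,k}$ for $n\geqslant3k$, since the circle embeds in the plane. We can reach the sharp bound by using the whole circle of eigenvalues.

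\begin{theorem}
Let $k\geqslant2$. There is an equivalence
\[
\Sigma^\infty_+\Map(S^1,V_{n,k})\simeq\bigvee_{r\geqslant0}D_r(S^1_+)
\]
if and only if $n\geqslant2k$.
\end{theorem}

\begin{proof}
Suppose that $n\geqslant2k$ and take $d=1$ in section \ref{sec:weight}. Regard the circle of eigenvalues as a simplicial set with one vertex and one non-degenerate edge, and choose the intervals $J_0,\dots,J_m$ inside that edge. Deleting the $J_i$ with $i\in S$ leaves $|S|$ closed arcs, one for each simplex of degree $|S|-1$. Define $\Phi_j(S)$ by the weights in these arcs, with $\bcal_0$ empty. As before, this is a filtration of the diagram $S\mapsto X^{\bcal(S)}$.

No arc is the whole circle. So for each arc we can choose a point outside it to serve as $\infty$ in that coordinate, and the arc becomes a compact interval in $\rr$. The proof of proposition \ref{prop:weight} uses a separate flow and a separate Cayley transform in each coordinate, so it shows that the filtration quotients are homogeneous. The remaining steps of proposition \ref{prop:section} and theorem \ref{thm:main} are unchanged.

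Conversely, $D_1(L)$ depends only on $\Sigma^\infty L$, because $\mcal_1(L)^c=L\wedge(W-0)^c$. Hence $D_1(S^1)$ is a retract of $D_1(S^1_+)$, and proposition \ref{prop:sharp} applies.
\end{proof}

For $n>k$, the theorem of Smale and Hirsch \cite{Hir59} identifies the space of immersions of a parallelised $k$--manifold $M$ in $\rr^n$ with $\Map(M,V_{n,k})$. Similarly, the immersions $\rr^k\to\rr^n$ which are standard outside a compact set form the space $\Omega^kV_{n,k}$. A compact $k$--dimensional polyhedron embeds in $\rr^{2k+1}$, so theorem \ref{thm:main} has the following consequence.

\begin{corollary}
Let $k\geqslant2$. If $n\geqslant k(k+1)$, the space of immersions $\rr^k\to\rr^n$ which are standard outside a compact set splits stably as the wedge of the finite spectra $D_r(S^k)$ for $r\geqslant1$. If $M$ is a closed parallelisable $k$--manifold and $n\geqslant2k(k+1)$, the space of immersions of $M$ in $\rr^n$ splits stably as the wedge of the finite spectra $D_r(M_+)$ for $r\geqslant1$.
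\end{corollary}

\begin{thebibliography}{MMSS01}

\bibitem[Aro99]{Aro99} G. Arone. A generalization of Snaith-type filtration. \emph{Trans. Amer. Math. Soc.}, 351:1123--1150, 1999.

\bibitem[Aro01]{Aro01} G. Arone. The Mitchell--Richter filtration of loops on Stiefel manifolds stably splits. \emph{Proc. Amer. Math. Soc.}, 129:1207--1211, 2001.

\bibitem[BO13]{BO13} D. Barnes and P. Oman. Model categories for orthogonal calculus. \emph{Algebr. Geom. Topol.}, 13:959--999, 2013.

\bibitem[B\"od87]{Bod87} C.-F. B\"odigheimer. Stable splittings of mapping spaces. In \emph{Algebraic topology (Seattle, 1985)}, Lecture Notes in Math. 1286, pages 174--187. Springer, 1987.

\bibitem[Bou87]{Bou87} A. K. Bousfield. On the homology spectral sequence of a cosimplicial space. \emph{Amer. J. Math.}, 109:361--394, 1987.

\bibitem[CM88]{CM88} M. C. Crabb and S. A. Mitchell. The loops on $U(n)/O(n)$ and $U(2n)/Sp(n)$. \emph{Math. Proc. Cambridge Philos. Soc.}, 104:95--103, 1988.

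\bibitem[Cra87]{Cra87} M. C. Crabb. On the stable splitting of $U(n)$ and $\Omega U(n)$. In \emph{Algebraic topology, Barcelona, 1986}, Lecture Notes in Math. 1298, pages 35--53. Springer, 1987.

\bibitem[Fra65]{Fra65} T. Frankel. Critical submanifolds of the classical groups and Stiefel manifolds. In \emph{Differential and combinatorial topology}, pages 37--53. Princeton Univ. Press, 1965.

\bibitem[Hir59]{Hir59} M. W. Hirsch. Immersions of manifolds. \emph{Trans. Amer. Math. Soc.}, 93:242--276, 1959.

\bibitem[HY19]{HY19} J. Hahn and A. Yuan. Multiplicative structure in the stable splitting of $\Omega SL_n(\mathbb C)$. \emph{Adv. Math.}, 348:412--455, 2019.

\bibitem[Kle01]{Kle01} J. R. Klein. The dualizing spectrum of a topological group. \emph{Math. Ann.}, 319:421--456, 2001.

\bibitem[Lur17]{Lur17} J. Lurie. \emph{Higher Algebra}. 2017.

\bibitem[Mil85]{Mil85} H. Miller. Stable splittings of Stiefel manifolds. \emph{Topology}, 24:411--419, 1985.

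\bibitem[MMSS01]{MMSS01} M. A. Mandell, J. P. May, S. Schwede and B. Shipley. Model categories of diagram spectra. \emph{Proc. London Math. Soc.}, 82:441--512, 2001.

\bibitem[MT24]{MT24} C. Malin and N. Taggart. Koszul duality and a classification of stable Weiss towers. Preprint, 2024.

\bibitem[Seg77]{Seg77} G. Segal. $K$-homology theory and algebraic $K$-theory. In \emph{$K$-theory and operator algebras}, Lecture Notes in Math. 575, pages 113--127. Springer, 1977.

\bibitem[Sna74]{Sna74} V. P. Snaith. A stable decomposition of $\Omega^nS^nX$. \emph{J. London Math. Soc.}, 7:577--583, 1974.

\bibitem[Tyn16]{Tyn16} P. Tynan. \emph{Equivariant Weiss calculus and loops of Stiefel manifolds}. PhD thesis, Harvard University, 2016.

\bibitem[Wei95]{Wei95} M. Weiss. Orthogonal calculus. \emph{Trans. Amer. Math. Soc.}, 347:3743--3796, 1995.

\bibitem[Wei98]{Wei98} M. Weiss. Erratum: Orthogonal calculus. \emph{Trans. Amer. Math. Soc.}, 350:851--855, 1998.

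\end{thebibliography}

\end{document}
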